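\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\title{Classification of simple Harish-Chandra modules over Lie algebras of vector fields on affine varieties}
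\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify simple weight modules with finite-dimensional weight spaces over the Lie algebra of vector fields on an arbitrary smooth affine variety with a torus action. Every such module is a tensor product of modules attached to finitely many distinguished closed orbits. Each non-trivial factor is either a quotient of a module of tensor fields or a highest weight module whose top is such a quotient. This extends the known classifications for the circle, for tori and for affine spaces. As an application we describe the modules for all spheres.
\end{abstract}

\section{Description of the results}\label{s1}

We work over $\C$. Let $X$ be a smooth irreducible affine variety with a faithful action of a torus $\TT$. The Lie algebra $\ft$ of $\TT$ is then a subalgebra of the Lie algebra $\Vect(X)$ of algebraic vector fields on $X$. A $\Vect(X)$-module $M$ is a {\em weight module} if $\ft$ acts on it diagonalizably, and we write $\supp(M)$ for its set of weights. A weight module is a {\em Harish-Chandra module} if all its weight spaces $M_\lambda$ are finite-dimensional.

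For $X=\TT=\C^*$ we get the Witt algebra $W$, the centerless Virasoro algebra. Its simple Harish-Chandra modules were classified by Mathieu \cite{M1}, see also \cite{MP}. Mazorchuk and Zhao \cite{MZ1} completed the picture by showing that a single non-zero finite-dimensional weight space forces a simple weight Virasoro module to be Harish-Chandra. In higher rank this implication fails \cite{MZ2}, and the main problem has been to extend the classification itself. This was done for $X=\TT$ by Billig and Futorny \cite{BF}, following \cite{BZ,MZ2}, and for $X=\C^n$ by Grantcharov and Serganova \cite{GS}, following \cite{XL}. Cuspidal modules over some nongraded Witt algebras are treated in \cite{LZZ}. On other varieties, for example on the sphere, work has concentrated on modules with a compatible action of functions, see \cite{BFN,BN}. As far as we know, the following has been open even for $\C^*\times\C$ and for the sphere.
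\vspace{1mm}

{\bf Question:} {\em What are the simple Harish-Chandra $\Vect(X)$-modules?}
\vspace{1mm}

We first answer this for the {\em models} $Y=(\C^*)^a\times\C^b$. Put $n=a+b$ and
\[
A=\C[x_1^{\pm1},\dots,x_a^{\pm1},x_{a+1},\dots,x_n],\qquad
\partial_i=\partial/\partial x_i,\qquad h_i=x_i\partial_i.
\]
Weights are taken with respect to the span $\h$ of the $h_i$. We regard $\Z^n$, with standard basis $\eps_i$, as a lattice in $\h^*$. The sublattice spanned by $\eps_1,\dots,\eps_a$ is denoted $\Z^a$. A {\em monomial change of coordinates} replaces $x_1,\dots,x_a$ by another basis of the group of invertible monomials, and multiplies each $x_i$ with $i>a$ by an invertible monomial. It does not change $\h$.

Let $\D$ be the algebra of differential operators on $Y$. Let $P$ be a simple weight $\D$-module, that is, a tensor product of simple modules of the form $x_i^{\lambda}\C[x_i^{\pm1}]$, $\C[x_i]$ or $\C[x_i^{\pm1}]/\C[x_i]$, the last two for $i>a$ only. Let $F$ be a simple weight $\gl_n$-module. The {\em tensor module} $T(P,F)$ is $P\otimes F$ with the action
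\begin{equation}\label{eqT}
f\partial_i\mapsto f\partial_i\otimes1+\sum_j\partial_j(f)\otimes E_{ji}.
\end{equation}
It is Harish-Chandra exactly when $F$ has finite-dimensional weight spaces (such $F$ are classified in \cite{Fe,M2}) and the addition map $\supp(P)\times\supp(F)\to\h^*$ has finite fibres.

We also need the semidirect product $\Vect(Y)\ltimes Ad$, in which $Ad$ is an abelian ideal and $[y,fd]=y(f)d$. Its Cartan subalgebra is $\h\oplus\C d$. Its tensor modules $T(P,F,s)$, where $s\in\C$, are obtained from $T(P,F)$ by letting $fd$ act as $sf$. For either algebra, a simple quotient of a Harish-Chandra tensor module is said to be of {\em tensor type}.

Now let $a\geq1$. Make any monomial change of coordinates, put $t=x_1$, and write $Y=\C^*\times Y'$, with $A'$ the algebra of functions on $Y'$. Then
\[
\Vect(Y)=\bigoplus_{k\in\Z}t^k\fl,\qquad \fl=\Vect(Y')\ltimes A'h_1.
\]
For a simple $\fl$-module $N$, let $t^k\fl$ act on $N$ by zero for $k>0$. Induce to $\Vect(Y)$ and denote the unique simple quotient by $L(N)$. If $N$ is of tensor type, we say that $L(N)$ is of {\em loop type}.

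\begin{theorem}\label{t1}
Let $Y=(\C^*)^a\times\C^b$. A non-trivial simple $\Vect(Y)$-module is a Harish-Chandra module if and only if it is of tensor type or of loop type. No non-trivial module is of both types.
\end{theorem}

Return to a general $X$. Let $O$ be a closed $\TT$-orbit, with stabilizer $S$ and normal space $V$ at one of its points. Every character of $S$ extends to $\TT$. Hence the normal bundle $Y_O=\TT\times_SV$ is isomorphic to the model $(\TT/S)\times V$, on which $\TT$ acts by rescaling the coordinates. We call $O$ {\em rigid} if $V^S=0$, or equivalently if $O$ is a connected component of $X^S$. Only finitely many stabilizers occur, so there are finitely many rigid orbits $O_1,\dots,O_p$. Write $Y_j=Y_{O_j}$.

Luna's slice theorem identifies suitable completions of $\Vect(X)$ and $\Vect(Y_j)$. We fix these identifications. Through them $\Vect(X)$ acts on every $\Vect(Y_j)$-module with finite-dimensional $\ft$-weight spaces, as explained in Section~\ref{s3}. Our answer to the Question is the following.

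\begin{theorem}\label{t2}
The simple Harish-Chandra $\Vect(X)$-modules are precisely the modules $M_1\otimes\dots\otimes M_p$, where
\begin{enumerate}
\item[{\rm(i)}] each $M_j$ is a simple $\Vect(Y_j)$-module which is trivial, of tensor type or of loop type;
\item[{\rm(ii)}] the map $\supp(M_1)\times\dots\times\supp(M_p)\to\ft^*$, given by restricting weights to $\ft$ and adding them, has finite fibres.
\end{enumerate}
The factors $M_j$ are determined by the module up to isomorphism.
\end{theorem}

For spheres the outcome depends on the parity of the dimension.

\begin{corollary}\label{cq}
Let $X=\{z_0^2+\dots+z_r^2=1\}$, $r\geq2$, and let $\TT$ be a maximal torus of $SO_{r+1}$.
\begin{enumerate}
\item[{\rm(a)}] If $r$ is even, every simple Harish-Chandra $\Vect(X)$-module is a tensor product of two modules, each trivial or of tensor type, attached to the two fixed points of $\TT$.
\item[{\rm(b)}] If $r=2m-1$, every such module is a tensor product of $m$ modules attached to the $m$ one-dimensional closed orbits. Factors of loop type do occur, and give modules whose weight multiplicities are not polynomially bounded.
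\end{enumerate}
\end{corollary}

The cases $b=0$ and $a=0$ of Theorem~\ref{t1} are the theorems of \cite{BF} and \cite{GS}, and we use \cite{GS} as an input. What is new is the mixed case, which cannot be avoided as soon as a rigid orbit is neither a point nor all of $X$, and the passage to arbitrary varieties. We do not treat modules in which only some weight spaces are finite-dimensional.

The paper has three further sections. Sections~\ref{s2} and~\ref{s3} contain the proofs of Theorems~\ref{t1} and~\ref{t2}, and Section~\ref{s4} contains corollaries.

\section{Proof of Theorem~\ref{t1}}\label{s2}

Put $\g=\Vect(Y)$. Lemma~\ref{lfin} shows that modules of loop type are Harish-Chandra. For the converse we consider the weight multiplicities along lines parallel to $\Z^a$. If they are bounded, Lemmas~\ref{lloc} and~\ref{lbdd} transfer a quadratic identity from $\C^n$ to $Y$, one variable at a time. By Lemma~\ref{lcov} this identity forces tensor type. If they are unbounded, Lemmas~\ref{lsm}--\ref{ltop} produce a highest weight vector, and the same identity then determines the top. The delicate point is the choice of coordinates in Lemma~\ref{lframe}. It compensates for the fact that $\g$ has no weights with a coordinate below $-1$ in the directions of $\C^b$.

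Let $\fl$ be $\Vect(Y)$ or $\Vect(Y)\ltimes Ad$. Then $\fl\otimes\fl$ is a module over $A\otimes A$. Let $I$ be the kernel of the multiplication $A\otimes A\to A$ and put
\[
J(\fl)=I^3(\fl\otimes\fl).
\]
We let $y\otimes z$ act on an $\fl$-module as $yz$.
\vspace{2mm}

\noindent
{\bf Basic Observation:} {\em $J(\fl)$ annihilates every tensor module. If it annihilates a non-zero vector of a simple module, then it annihilates the module.}

\begin{proof}
By \eqref{eqT}, the action of $(fy)(gz)$ on a tensor module involves at most two derivatives of $f$ and $g$ altogether. This gives the first claim. The second holds because $J(\fl)$ is stable under the adjoint action of $\fl$.
\end{proof}

A weight module is called {\em bounded} if its multiplicities are bounded. The Witt algebra $W$ has a basis $e_k$, $k\in\Z$, with $[e_k,e_l]=(l-k)e_{k+l}$. We use the following published results.
\begin{enumerate}
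\item[(A)] \cite{M1,MP} A non-trivial simple Harish-Chandra $W$-module is a highest weight module, a lowest weight module, or belongs to the intermediate series. Only in the last case is it bounded. In that case it has a basis $v_m$, with $m$ running over a coset of $\Z$ from which $0$ may be omitted, and $e_kv_m=(m+\kappa k)v_{m+k}$ for some $\kappa\in\C$.
\item[(B)] \cite[Theorem~1]{MZ2} Let $K$ be a non-trivial simple Harish-Chandra module over $\Vect((\C^*)^a)$. Either $K$ is bounded and every non-zero element of its coset modulo $\Z^a$ is a weight, or some surjective homomorphism $\Z^a\to\Z$ is bounded above on $\supp(K)-\lambda$, where $\lambda\in\supp(K)$.
\item[(C)] \cite[Section~3]{BF} For a bounded weight $W$-module of finite length there is $r$ such that all elements $\sum_{i=0}^r(-1)^i\binom ri e_{k-i}e_{l+i}$ annihilate it.
\item[(D)] \cite{GS}, and \cite{M1} for $n=1$. Every non-trivial simple Harish-Chandra $\Vect(\C^n)$-module is a subquotient of a tensor module.
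\end{enumerate}
By (A), a bounded weight $W$-module supported on one coset of $\Z$ has finite length.

Let $0\neq\gamma\in\Z^a$. A {\em $\gamma$-line} of a weight $\g$-module $M$ is a subspace $\bigoplus_kM_{\lambda+k\gamma}$. Put $\tau=x^\gamma$ and choose $h\in\h$ with $\gamma(h)=1$. The elements $e_k=\tau^kh$ span a copy of $W$, which preserves every $\gamma$-line. For $y\in\g$ put $c(y)=y(\tau)/\tau\in A$. Then
\begin{equation}\label{eq1}
[\tau^ky,\tau^lz]=\tau^{k+l}\big([y,z]+l\,c(y)z-k\,c(z)y\big).
\end{equation}
We have $\g=Ah\oplus\ker c$. A weight vector $y$ lying in one of these two summands will be called {\em pure}. We put $\delta(y)=1$ for the first summand and $\delta(y)=0$ for the second. If $y$ is pure of weight $\alpha$, then
\begin{equation}\label{eq2}
[e_m,\tau^ky]=\big(k+\alpha(h)-\delta(y)m\big)\tau^{k+m}y.
\end{equation}
In particular, $W$ acts non-trivially on every non-trivial $\g$-module.

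The first lemma is a variant of the argument of \cite{BZ}.

\begin{lemma}\label{lfin}
Let $N$ be a simple quotient of a tensor module $T$ over $\fl=\Vect(Y')\ltimes A'h_1$. As a space graded by weights, each $h_1$-eigenspace of $L(N)$ is a quotient of a finite direct sum of shifted copies of $T$. In particular, modules of loop type are Harish-Chandra modules.
\end{lemma}

\begin{proof}
The $A'$-module $\fl$ is free on $h_1,\partial_2,\dots,\partial_n$. So the eigenspace lying $k$ steps below $N$ is the sum of the images of finitely many maps
\[
\pi:(A')^{\otimes r}\otimes T\to L(N),\quad
f_1\otimes\dots\otimes f_r\otimes u\mapsto(t^{-k_1}f_1y_1)\cdots(t^{-k_r}f_ry_r)\bar u.
\]
Here the $y_j$ are basis elements, $k_j>0$, $\sum k_j=k$, and $\bar u$ is the image of $u$ in $N$.

Since $L(N)$ is simple, a vector of this eigenspace vanishes if it is killed by all products $z_1\cdots z_q$ with $z_j\in t^{l_j}\fl$, $l_j>0$ and $\sum l_j=k$. Fix such a product, apply it to the expression above, and move the $z_j$ to the right. Each resulting term is obtained by $q+r\leq2k$ operations, each of which is a bracket or an action of $\fl$ on $T$. By \eqref{eq1} and \eqref{eqT} these operations are bidifferential operators of order at most one. So the result is the image in $N$ of a polydifferential expression in $f_1,\dots,f_r,u$ of order at most $2k$.

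It follows that $\pi$ vanishes on $I_r^{2k+1}((A')^{\otimes r}\otimes T)$, where $I_r$ is the kernel of the multiplication $(A')^{\otimes(r+1)}\to A'$. The ideal $I_r$ is generated by finitely many weight vectors, namely the differences of two copies of one coordinate. Hence the quotient is spanned by the subspaces $\omega(1\otimes\dots\otimes1\otimes T)$, where $\omega$ runs over the monomials of degree at most $2k$ in these generators.
\end{proof}

In a tensor module multiplication by $x^\gamma$ is bijective, so all lines of a module of tensor type are bounded. In a non-trivial module of loop type some $\eps_1$-line has a non-trivial simple $W$-subquotient whose weights are bounded above. This line is unbounded by (A). So the two types exclude each other, and it remains to show that there are no other modules.

The next proof uses the cover introduced in \cite{BF} and a tensor factorization as in \cite{XL}.

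\begin{lemma}\label{lcov}
Let $\fl$ be $\Vect(Y)$ or $\Vect(Y)\ltimes Ad$. A non-trivial simple Harish-Chandra $\fl$-module $N$ annihilated by $J(\fl)$ is of tensor type.
\end{lemma}

\begin{proof}
Let $A$ and $\fl$ act on $\Hom(A,N)$ by
\[
(f\varphi)(g)=\varphi(fg),\qquad (z\varphi)(g)=z\,\varphi(g)-\varphi(z(g)),
\]
where $Ad$ acts on $A$ by zero. The commutator of the operators $z$ and $f$ is $z(f)$. Let $\widehat N\neq0$ be the span of the maps $\varphi_{y,u}:g\mapsto(gy)u$, with $y\in\fl$ and $u\in N$. We have $f\varphi_{y,u}=\varphi_{fy,u}$ and $z\varphi_{y,u}=\varphi_{[z,y],u}+\varphi_{y,zu}$. So $\widehat N$ is stable under $A$ and $\fl$, and it is a weight module.

We check that $\widehat N$ is Harish-Chandra. Let $y$ be one of the $\partial_i$, or $d$. Let $u$ have non-zero weight, and choose $h$ in the Cartan subalgebra with $hu=u$. For $f,x\in A$, the relation $J(\fl)N=0$ gives
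\[
\varphi_{x^3fy,\,u}=3\varphi_{x^2fy,\,(xh)u}-3\varphi_{xfy,\,(x^2h)u}+\varphi_{fy,\,(x^3h)u}.
\]
Apply this with $x=x_i$, and with $x=x_i^{-1}$ for $i\leq a$. By induction on $\sum|\alpha_i|$, the space $\widehat N$ is spanned by those $\varphi_{x^\alpha y,u}$ for which either all $|\alpha_i|\leq2$ or $u$ has weight zero. In each weight these span a finite-dimensional space.

The map $\varphi\mapsto\varphi(1)$ is an $\fl$-homomorphism $\widehat N\to N$ which is non-zero on every non-zero $A$-submodule. So every non-zero $(A,\fl)$-submodule maps onto $N$. Fix $\lambda\in\supp(N)$. Choose such a submodule with $\lambda$-weight space of least dimension, and let $T$ be generated by that weight space. Then $T$ is a simple $(A,\fl)$-module, it is Harish-Chandra, and $N$ is a quotient of it. We show that $T$ is a tensor module.

For $\omega=\sum f_j\otimes g_j\in A\otimes A$ and $z\in\fl$, let $\rho(\omega,z)$ be the operator $\sum f_j\circ(g_jz)$ on $T$. If $\omega\in I^3$, then
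\[
(\rho(\omega,z)\varphi_{y,u})(g)=\sum_j(g_jz)(f_jgy)u-\sum_j\big(g_j\,z(f_jg)\,y\big)u=0.
\]
Indeed, the first sum vanishes because $J(\fl)N=0$, and the second because $\omega\in I^2$.

The actions of $A$ and of the $\partial_i$ make $T$ a $\D$-module. Write $\nabla_i$ for the action of $\partial_i$. Put $\xi^\nu=\prod_i(1\otimes x_i-x_i\otimes1)^{\nu_i}$ and
\[
L_{\nu,i}=\rho(\xi^\nu,\partial_i)\quad(\nu\neq0),\qquad K_\nu=\rho(\xi^\nu,d),
\]
omitting the $K_\nu$ if $\fl=\Vect(Y)$. These operators commute with $A$, since the derivations of $A$ which they induce are zero. They commute with the $\nabla_j$, since $\partial_j\otimes1+1\otimes\partial_j$ kills $\xi^\nu$. For the first reason, their commutators are computed in the second tensor factor, with the first as a parameter. So they satisfy the same relations as the elements $x^\nu\partial_i$ and $x^\nu d$. By Taylor's formula modulo $I^3$, the elements $f\partial_i$ and $fd$ act as
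\begin{equation}\label{eq3}
f\nabla_i+\sum_{\nu\neq0}\frac{\partial^\nu(f)}{\nu!}L_{\nu,i}
\qquad\text{and}\qquad\sum_\nu\frac{\partial^\nu(f)}{\nu!}K_\nu.
\end{equation}

Put $E_{ji}=L_{\eps_j,i}$ and $E=\sum_iE_{ii}$. By \eqref{eq3}, $h_i$ acts as $x_i\nabla_i+E_{ii}$. The operators $x_i\nabla_i$ and $E_{ii}$ all commute with each other and with $K_0$, so they preserve the weight spaces of $T$ and have a common eigenvector. Now $E$ commutes with $\D$, and $\ad E$ has eigenvalue $|\nu|-1\geq0$ on $L_{\nu,i}$ and $|\nu|\geq0$ on $K_\nu$. As $T$ is simple, $E$ is therefore a scalar. Hence $L_{\nu,i}=0$ for $|\nu|\geq2$ and $K_\nu=0$ for $\nu\neq0$, while $K_0$ is a scalar.

Thus $T$ is a simple module over $\D\otimes U(\gl_n)$. An eigenvector of the $x_i\nabla_i$ generates a weight $\D$-module of finite length, which contains a simple module $P$. Since $P$ has only scalar endomorphisms, $T=P\otimes F$ for a simple weight $\gl_n$-module $F$. Now \eqref{eq3} becomes \eqref{eqT}.
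\end{proof}

In the next two lemmas, when $a\geq1$, we take $\gamma=\eps_1$, $t=x_1$ and $h=h_1$. We write $\fl$ for the centralizer of $h_1$ in $\g$, and $y_k=t^ky$ for $y\in\fl$. Let $\g^+=\Vect(\C\times Y')\subset\g$. It contains $e_{-1}$ and all $y_k$ with $k\geq0$.

\begin{lemma}\label{lloc}
Let $M$ be a weight $\g$-module whose $\eps_1$-lines are bounded. For every such line and all $y,z\in\fl$ there is $r$ with the following property. For all $v$ in the line and all $s\in\Z$, the function $k\mapsto y_kz_{s-k}v$ is a polynomial of degree less than $r$.
\end{lemma}

\begin{proof}
We may assume that $y$ and $z$ are pure. For a function $G$ of several integer variables, including $k$ and $l$, put $\Delta_{kl}G=G(k+1,l)-G(k,l+1)$. Call $(y,z)$ {\em local} if, on each line, $y_kz_l$ is killed by some power of $\Delta_{kl}$. We must show that all pairs are local. The pair $(h,h)$ is local by (C). By \eqref{eq1} we have $\Delta_{kl}^2[y_k,z_l]=0$, so locality is symmetric. It is therefore enough to show that $(y,z)$ is local whenever $(h,z)$ is.

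Fix a line. All the $y_j$ map it into one and the same line. Hence there is $r$, independent of $j$, such that on our line $\Delta_{kl}^r$ kills
\[
[y_j,e_kz_l]=[y_j,e_k]z_l+e_k[y_j,z_l].
\]
The last summand is killed by $\Delta_{jl}^2$. By \eqref{eq2} we have $\Delta_{jk}[y_j,e_k]=-(1+\delta(y))y_{j+k+1}$. Applying $\Delta_{kl}^r\Delta_{jl}^2\Delta_{jk}$ to the displayed identity, we conclude that $\Delta_{kl}^{r+2}$ kills $y_kz_l$.
\end{proof}

\begin{lemma}\label{lbdd}
Let $M$ be a simple Harish-Chandra $\g$-module whose $\eps_i$-lines are bounded for all $i\leq a$. Then $J(\g)M=0$.
\end{lemma}

\begin{proof}
We use induction on $a$. The case $a=0$ follows from (D) and the Basic Observation. Let $a\geq1$ and let $M$ be non-trivial. We first show that $M$ has a simple $\g^+$-submodule.

Let $M'$ be a non-zero $\g^+$-submodule. Let $M''$ consist of those $v\in M$ such that, for every $y\in\fl$, we have $y_kv\in M'$ for $k\gg0$. It contains $M'$. For $v\in M''$ and $z\in\fl$ write
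\[
y_kz_lv=[y_k,z_l]v+z_ly_kv.
\]
The first term lies in $M'$ for $k\gg0$ by \eqref{eq1}. By Lemma~\ref{lloc} the second is a linear combination of the vectors $z_jy_{k+l-j}v$ with $0\leq j<r$, where $r$ does not depend on $k$. These also lie in $M'$ for $k\gg0$. So $M''$ is a $\g$-submodule, and $M''=M$.

Choose an $\eps_1$-line on which $W$ acts non-trivially. It has finite length and at least one non-trivial composition factor. By (A) it has a weight $\lambda$ such that $e_{-1}:M_{\lambda+(k+1)\eps_1}\to M_{\lambda+k\eps_1}$ is bijective for all $k\geq0$, and $e_k:M_\lambda\to M_{\lambda+k\eps_1}$ is bijective for $k\gg0$. Since $M''=M$, we get $M_{\lambda+k\eps_1}\subset M'$ for $k\gg0$, and hence $M_\lambda\subset M'$. The weight $\lambda$ does not depend on $M'$. So the intersection of all non-zero $\g^+$-submodules is non-zero, and it is a simple $\g^+$-module.

Let $v\neq0$ be a weight vector in this submodule. By induction, $J(\g^+)v=0$. For $\Omega\in J(\g^+)$ put $\Omega(k,l)=(t^k\otimes t^l)\Omega$. These elements span $J(\g)$, and they kill $v$ when $k,l\geq0$. For $z\in\fl$ and $s\in\Z$ consider the function
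\[
(k,l)\mapsto z_{s-k-l}\,\Omega(k,l)\,v
\]
on $\Z^2$. Apply Lemma~\ref{lloc} to the first two factors and to the last two. It shows that this function is polynomial, of bounded degree, along the directions $(1,0)$ and $(1,-1)$. So it is a polynomial. It vanishes for $k,l\geq0$, and hence identically. Thus $\g$ kills $\Omega(k,l)v$, which gives $\Omega(k,l)v=0$. The Basic Observation completes the proof.
\end{proof}

Lemmas~\ref{lcov} and~\ref{lbdd} settle the case of bounded lines. For the rest of this section $M$ is a non-trivial simple Harish-Chandra $\g$-module with an unbounded $\eps_i$-line for some $i\leq a$. We start with a dimension count of the kind used in \cite{M1,MZ1,MZ2}.

\begin{lemma}\label{lsm}
Let $0\neq\gamma\in\Z^a$ and $\tau=x^\gamma$. Assume that, for some $\lambda$, the numbers $\dim M_{\lambda-k\gamma}$, $k\geq0$, are unbounded. Then:
\begin{enumerate}
\item[{\rm(i)}] for all $v\in M$ and $y\in\g$ we have $(\tau^ky)v=0$ for $k\gg0$;
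\item[{\rm(ii)}] for every $h\in\h$ with $\gamma(h)=1$, the element $\tau^{-2}h$ acts injectively on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $h$ with $\gamma(h)=1$. Choose a finite set $\Sigma$ of pure elements which contains $h$, $\tau h$, generators of the $A$-module $\ker c$, and the elements $fh$ for $f$ in a set of monomials generating $A$. For $y\in\Sigma$ of weight $\alpha$, the element $\tau^ky$ maps $M_{\lambda-k\gamma}$ to the fixed space $M_{\lambda+\alpha}$. So there are arbitrarily large $k$ for which some $0\neq v\in M_{\lambda-k\gamma}$ is killed by all of $\tau^k\Sigma$. Fix such $k\geq1$ with all $k+\alpha(h)\neq0$.

Let $\fa$ be the annihilator of $v$ in $\g$, and let $\fs=\{y\in\g:\tau^my\in\fa\text{ for }m\gg0\}$. Since $\fa$ contains $e_k$ and $e_{k+1}$, it contains $e_m$ for $m\gg0$. Then \eqref{eq2} gives $\Sigma\subset\fs$. If $fh\in\fs$ and $y\in\fs$ is pure, then for $l,m\gg0$ the algebra $\fa$ contains
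\[
[\tau^mfh,\tau^ly]=\tau^{m+l}\big([fh,y]+(l-\delta(y)m)fy\big).
\]
Varying $m$ with $m+l$ fixed, we get $fy\in\fs$. Hence $\fs=\g$. By \eqref{eq1} the vectors satisfying (i) form a submodule, and (i) follows.

Suppose that $e_{-2}$ kills some $w\neq0$. By (i), so does $e_m$ for $m\gg0$, and these elements generate $W$. By (i) and \eqref{eq2}, with $m=-k$ and $k\gg0$, every pure element kills $w$. This is impossible, as $M$ is non-trivial.
\end{proof}

\begin{lemma}\label{lframe}
After a monomial change of coordinates the following hold, with $t=x_1$.
\begin{enumerate}
\item[{\rm(i)}] The conclusions of Lemma~\ref{lsm} hold for all $\gamma\in\Z^a$ with $\gamma_1>0$. If $b=0$, the eigenvalues of $h_1$ on $M$ are bounded above.
\item[{\rm(ii)}] The $\eps_j$-lines of $M$ are bounded for $2\leq j\leq a$.
\item[{\rm(iii)}] For each $i>a$, the element $\partial_i$ acts injectively and $t\partial_i$ acts locally nilpotently.
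\end{enumerate}
\end{lemma}

\begin{proof}
For some $\lambda$ the Harish-Chandra $\Vect((\C^*)^a)$-module $\bigoplus_{\alpha\in\Z^a}M_{\lambda+\alpha}$ is unbounded. By (B), its non-trivial bounded simple subquotients have a weight in common, so there are finitely many of them, counted with multiplicity. The trivial ones contribute to one weight only. Hence there is a non-trivial simple subquotient $K$ as in the second case of (B). Change $x_1,\dots,x_a$ so that the homomorphism in (B) becomes $\gamma\mapsto\gamma_1$. If $b=0$, then $K=M$.

Let $\gamma_1>0$, and choose $h$ in the span of $h_1,\dots,h_a$ with $\gamma(h)=1$. Some $\gamma$-line of $K$ has a non-trivial simple $W$-subquotient. Its weights are bounded above, so by (A) it is unbounded. Thus Lemma~\ref{lsm} applies, and (i) holds.

Suppose that an $\eps_j$-line is unbounded, with $2\leq j\leq a$. By Lemma~\ref{lsm}(i), for one choice of sign, $x_j^{\pm2m}t^{-2}h_1$ kills a given non-zero vector for $m\gg0$. This contradicts Lemma~\ref{lsm}(ii) for $\gamma=\eps_1\mp m\eps_j$. So (ii) holds.

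Fix $i>a$. Each $t^k\partial_i$ is locally nilpotent in the adjoint representation, so it acts on $M$ either injectively or locally nilpotently. By (i) the latter holds for $k\gg0$. We claim that it does not hold for all $k$.

Suppose that it does. Put $w(m,q)=t^mx_i^q\partial_i$, so that
\[
[w(m,q),w(m',q')]=(q'-q)\,w(m+m',q+q'-1).
\]
Take $v\neq0$. By (i) there is $C\geq1$ such that $w(m,q)v=0$ for $m\geq C$ and $q=1,2,3$. Taking brackets with $w(C,2)$, we get $w(m,q)v=0$ whenever $q\geq1$ and $m\geq Cq$. Let $z=w(-C-1,0)$, and choose $j$ such that $v'=z^jv\neq0$ and $zv'=0$. The element $(\ad z)^rw(m,q)$ is a multiple of $w(m-r(C+1),q-r)$, and this multiple is non-zero for $r\leq q$. Hence the annihilator $\fa$ of $v'$ contains $w(m,q)$ for $q>j$ and $m\geq Cq+j$.

Since $z\in\fa$, we may apply $(\ad z)^{q-q'}$ to these elements. We obtain $w(m',q')\in\fa$ for $m'\geq j+q'(C+1)-q$. Letting $q$ grow, we see that $\fa$ contains $w(m',q')$ for all $m'\in\Z$ and $q'\geq0$. By (i) it also contains $t^lx_ih_1$ for $l\gg0$. Now
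\[
[t^mh_i,t^lx_ih_1]=t^{m+l}x_ih_1-m\,w(m+l,2),\qquad
[\partial_i,t^{-2}x_ih_1]=t^{-2}h_1.
\]
So $t^{-2}h_1\in\fa$, which contradicts Lemma~\ref{lsm}(ii). This proves the claim.

Let $q_i$ be the largest $k$ for which $t^k\partial_i$ is injective. Replace $x_i$ by $t^{-q_i}x_i$ for each $i>a$. This replaces $\partial_i$ by $t^{q_i}\partial_i$, so (iii) holds. It does not affect (i) and (ii).
\end{proof}

We keep these coordinates, and write $\g=\bigoplus_kt^k\fl$ as before. The descent in the next proof is modelled on the notion of depth in \cite{MoP}.

\begin{lemma}\label{ltop}
Some non-zero vector of $M$ is annihilated by $t^k\fl$ for all $k>0$.
\end{lemma}

\begin{proof}
For $b=0$ this follows from Lemma~\ref{lframe}(i). Let $b\geq1$. We first prove the following statement about supports, for any $\lambda$ and any $i>a$.
\begin{enumerate}
\item[$(*)$] For all sufficiently large $m$, there is no weight $\lambda+\nu$ of $M$ with $\nu\in\Z^n$, $\nu_1\geq m$, $\nu_i\geq-m$, and $\nu_j\geq0$ for all other $j>a$.
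\end{enumerate}
By Lemma~\ref{lframe}, the set $\supp(M)$ is stable under subtraction of $\eps_j$ for $j>a$, and under subtraction of $2\gamma$ for $\gamma\in\Z^a$ with $\gamma_1>0$. So a weight as in $(*)$ gives a weight $\lambda+\rho+m(\eps_1-\eps_i)$, where $\rho\in\Z^a$ has $\rho_1\in\{-1,-2\}$ and all other coordinates in $\{0,1\}$. If $(*)$ fails, the same $\rho$ occurs for arbitrarily large $m$.

Consider the $\mathfrak{sl}_2$-triple $e=t\partial_i$, $f=-t^{-1}x_i^2\partial_i$, $[e,f]=-2h_i$. Since $e$ is locally nilpotent, for arbitrarily large $m$ there is a vector $v_m\neq0$ of weight $\lambda+\rho+m(\eps_1-\eps_i)$ with $ev_m=0$. Its $[e,f]$-eigenvalue is $2m$ plus a constant, so $f^mv_m\neq0$ for large $m$. These vectors lie in $M_{\lambda+\rho}$ and give infinitely many eigenvalues of the Casimir element of the triple. This contradicts $\dim M_{\lambda+\rho}<\infty$, and proves $(*)$.

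For $k\geq1$ and $i>a$, let $\g^{k,i}$ be spanned by the weight vectors in $t^k\fl$ whose weight $\nu$ has $\nu_i\geq-1$ and $\nu_j\geq0$ for all other $j>a$. Then $t^k\fl=\sum_{i>a}\g^{k,i}$. Let $v\in M$. By $(*)$, the vector $v$ is killed by $t^k\fl$ for $k\gg0$. Also by $(*)$, for each $k\geq1$ and $i>a$ it is killed by all sufficiently long products of elements of $\g^{k,i}$.

Let $k\geq0$ be minimal such that $M^k=\{v:(t^l\fl)v=0\text{ for all }l>k\}$ is non-zero, and suppose that $k\geq1$. The elements of $t^k\fl$ preserve $M^k$ and commute on it. Start with a non-zero vector of $M^k$, and apply a longest product of elements of $\g^{k,a+1}$ which does not kill it. Then do the same with $\g^{k,a+2},\dots,\g^{k,n}$. The result is a non-zero vector of $M^{k-1}$, a contradiction. Hence $k=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t1}]
By Lemma~\ref{ltop} and the PBW theorem, $M$ has a top $h_1$-eigenspace $N$. It is a simple Harish-Chandra $\fl$-module and $M\cong L(N)$. It is non-trivial, because $M$ is.

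The $\g^+$-module $U(\g^+)N$ has a unique maximal submodule, and this meets $N$ trivially. By Lemma~\ref{lframe}(ii), the simple quotient satisfies the hypothesis of Lemma~\ref{lbdd} for the model $\C\times Y'$. So it is annihilated by $J(\g^+)$. Since $J(\fl)\subset J(\g^+)$, we get $J(\fl)N=0$. By Lemma~\ref{lcov}, $N$ is of tensor type. Thus $M$ is of loop type.
\end{proof}

\section{Proof of Theorem~\ref{t2}}\label{s3}

We show in Lemma~\ref{lcont} that a Harish-Chandra module depends only on the formal neighbourhoods of the rigid orbits. Theorem~\ref{t2} then follows from Theorem~\ref{t1}.

From now on $\g=\Vect(X)$ and $A=\C[X]$. Both are graded by the characters of $\TT$. Put $B=A_0$. Each $\g_\alpha$ is a finitely generated $B$-module, and the maximal ideals of $B$ correspond to the closed orbits. For the ideal $\fm$ of a closed orbit $O$ we have $[\fm^r\g_\alpha,\g_\beta]\subset\fm^{r-1}\g_{\alpha+\beta}$. So we can form the graded Lie algebra
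\[
\widehat\g_O=\bigoplus_\alpha\varprojlim_r\g_\alpha/\fm^r\g_\alpha,
\]
and similarly the algebra $\widehat A_O$.

Luna's slice theorem \cite{Lu} provides an affine $\TT$-variety with strongly \'etale maps to $X$ and to $Y_O$, under which one closed orbit goes isomorphically to $O$ and to the zero section. Vector fields lift uniquely along \'etale maps. Hence $\widehat A_O$ and $\widehat\g_O$ are isomorphic, compatibly with $\ft$, to the corresponding completions for $Y_O$ at the zero section.

If $O$ is not rigid, then $Y_O$ has an invariant coordinate $u$, and $\partial/\partial u$ is an invariant vector field. Approximating these two, we find
\begin{equation}\label{eq4}
y_0\in\g_0,\quad g_0\in B\qquad\text{with}\qquad y_0(g_0)\notin\fm.
\end{equation}
Let $\fr\subset B$ be the intersection of the maximal ideals of the rigid orbits, with $\fr=B$ if there are none.

\begin{lemma}\label{lcont}
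Let $M$ be a Harish-Chandra $\g$-module. For all $\lambda$ and $\alpha$ there is $r$ such that $(\fr^r\g_\alpha)M_\lambda=0$.
\end{lemma}

\begin{proof}
We first show that every ideal $\fa$ of finite codimension in $\g_0$ contains $\fr^r\g_0$ for some $r$. The computation is of a classical kind, compare \cite{Gr}.

The ideal $\fb=\{f\in B:f\g_0\subset\fa\}$ of $B$ is stable under $\g_0$, because $y(f)z=[y,fz]-f[y,z]$. We claim that
\begin{equation}\label{eq5}
y\in\fa,\ f\in B,\ fy\in\fa\quad\Longrightarrow\quad y(f)^2\in\fb.
\end{equation}
Indeed, put $w=y(f)y$. For $g\in B$ we have $2gw=[y,fgy]-[fy,gy]\in\fa$. So for $z\in\g_0$ we get
\[
y(f)^2z=w(f)z=[w,fz]-[fw,z]-z(f)w\in\fa.
\]

Suppose that $\fb$ is contained in the maximal ideal $\fm$ of a non-rigid orbit. Choose a minimal prime $\mathfrak{p}$ over $\fb$ with $\mathfrak{p}\subset\fm$. It is stable under $\g_0$, see \cite{Se}. Take $y_0$ and $g_0$ as in \eqref{eq4}. Then $y_0(g_0)\notin\mathfrak{p}$, so $g_0$ is not constant modulo $\mathfrak{p}$. Since $\fa$ has finite codimension, there is a non-zero polynomial $\phi$ with $y=\phi(g_0)y_0\in\fa$. For the same reason there is a non-constant polynomial $\psi$ with $\psi(g_0)y\in\fa$. For $f=\psi(g_0)$ we get $y(f)=\phi(g_0)\psi'(g_0)y_0(g_0)\notin\mathfrak{p}$, which contradicts \eqref{eq5}. Hence $\fb$ contains a power of $\fr$, as required.

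Apply this to the annihilator of $M_\lambda+M_{\lambda+\alpha}$ in $\g_0$. This proves the lemma for $\alpha=0$, and shows in general that $[\fr^r\g_0,\g_\alpha]$ kills $M_\lambda$ for some $r$. Let $\alpha\neq0$, and choose $h\in\ft$ with $\alpha(h)=1$. For $f\in B$, $g\in A_\alpha$ and $y\in\g_\alpha$ we have
\[
[fh,gh]=fgh,\qquad[fh,y]=fy-y(f)h.
\]
By the first identity, $[\fr^r\g_0,\g_\alpha]$ contains $\fr^rA_\alpha h$. By the second, it then contains $\fr^{r+1}\g_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Put $\widehat\g=\widehat\g_{O_1}\oplus\dots\oplus\widehat\g_{O_p}$. By the Chinese remainder theorem, $\widehat\g_\alpha$ is the $\fr$-adic completion of $\g_\alpha$. So, by Lemma~\ref{lcont}, every Harish-Chandra $\g$-module extends uniquely to a $\widehat\g$-module on which the action is continuous, in the sense of that lemma. The extension has the same submodules and the same homomorphisms.

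The zero section is the only rigid orbit in $Y_j$. Indeed, the fibrewise scaling action of $\C^*$ commutes with $\TT$ and permutes the finitely many rigid orbits. So it fixes each of them, and they are closed. Hence Lemma~\ref{lcont} gives the same extension property for $\Vect(Y_j)$ and $\widehat\g_{O_j}$. This defines the action of $\g$ used in the statement of the theorem. Note that (ii) says exactly that $M_1\otimes\dots\otimes M_p$ has finite-dimensional $\ft$-weight spaces, and then so does each $M_j$.

Put $\g'=\Vect(Y_1)\oplus\dots\oplus\Vect(Y_p)$. Its graded components, like those of $\g$, are dense in those of $\widehat\g$. So on a continuous $\widehat\g$-module the algebras $\g$ and $\g'$ have the same submodules and homomorphisms.

Let $M$ be a simple Harish-Chandra $\g$-module. Then $M$ is a simple $\g'$-module. The sum $\h'$ of the Cartan subalgebras of the $\Vect(Y_j)$ contains the image of $\ft$, so it preserves the finite-dimensional $\ft$-weight spaces and has an eigenvector. Therefore $M$ is a weight module for $\h'$, with finite-dimensional weight spaces.

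Recall that a simple weight module is determined by any one of its non-zero weight spaces, viewed as a module over the centralizer of the Cartan subalgebra in the enveloping algebra. Moreover, every simple module over this centralizer on which the Cartan subalgebra acts by scalars arises in this way. For $\g'$ the centralizer is the tensor product of the centralizers for the summands. So its finite-dimensional simple modules are tensor products. Hence $M\cong M_1\otimes\dots\otimes M_p$ for uniquely determined simple Harish-Chandra $\Vect(Y_j)$-modules $M_j$. They satisfy (ii), and they satisfy (i) by Theorem~\ref{t1}.

Conversely, let the $M_j$ satisfy (i) and (ii). They are Harish-Chandra by Theorem~\ref{t1}, so they have only scalar endomorphisms. Their tensor product is therefore a simple $\g'$-module. Hence it is a simple $\g$-module, and it is Harish-Chandra by (ii).
\end{proof}

\section{Corollaries from Theorems~\ref{t1} and~\ref{t2}}\label{s4}

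Theorem~\ref{t2} immediately gives:

\begin{corollary}
If $X$ has no rigid orbits, then the trivial module is the only simple Harish-Chandra $\Vect(X)$-module. If all rigid orbits are points, then no factor of loop type occurs.
\end{corollary}

The passage to a quotient in the definition of tensor type is needed only for the terms of the de Rham complex. For $a=0$ and for $b=0$ this is known, see \cite{LLZ}, and the argument is the same in general.

\begin{corollary}
A non-trivial module of tensor type is a tensor module $T(P,F)$ or $T(P,F,s)$, unless it is a quotient of $T(P,\Lambda^k\C^n)$ or of $T(P,\Lambda^k\C^n,0)$ for some $k$.
\end{corollary}

\begin{proof}
Let $T$ be a Harish-Chandra tensor module on a model $Y$, and let $A=\C[Y]$. By \eqref{eqT}, the operators coming from $A$ and $\Vect(Y)$ generate the image of $\D\otimes U(\gl_n)$. So $T$ is simple under their joint action. This settles the case $s\neq0$, and it remains to consider $T=T(P,F)$.

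Let $u$ be a linear form in the $x_i$, and let $\partial,\partial'$ be constant vector fields. Identify $\gl_n$ with the linear vector fields. By \eqref{eqT}, the element $(u\otimes1-1\otimes u)^2(f\partial\otimes\partial')$ acts on $T$ as $2f\otimes q$, where
\[
q=\partial(u)\,(u\partial')-(u\partial)(u\partial')\in U(\gl_n).
\]
The span $Q$ of all such $q$ is stable under the adjoint action of $\gl_n$. If $QF=0$, then $E_{ii}^2=E_{ii}$ on $F$. In this case $F$ is finite-dimensional with weights in $\{0,1\}^n$, so it is an exterior power of $\C^n$.

Otherwise no non-zero vector of $F$ is killed by $Q$. Then every non-zero submodule $T'\subset T$ contains the non-zero $A$-submodule $(A\otimes Q)T'$. The largest $A$-submodule of $T'$ is stable under $\Vect(Y)$, so it equals $T$. Thus $T$ is simple.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cq}]
Write the equation of $X$ as $\sum_{j=1}^mu_jv_j+w^2=1$ if $r=2m$, and as $\sum_{j=1}^mu_jv_j=1$ if $r=2m-1$. The $j$-th factor of $\TT=(\C^*)^m$ scales $u_j$ and $v_j$ with opposite weights.

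Consider a point at which exactly $k$ of the pairs $(u_j,v_j)$ are non-zero. Its orbit has dimension $k$. The fixed locus of its stabilizer is a quadric of dimension $2k$ in the first case and $2k-1$ in the second. So the rigid orbits are the two points $w=\pm1$, $u=v=0$ in the first case. In the second case they are the $m$ curves $u_jv_j=1$ on which all other coordinates vanish. The descriptions in (a) and (b) now follow from Theorem~\ref{t2}.

In case (b), the model of the first curve is $\C^*\times\C^{2m-2}$, with coordinates $t=u_1$ and $u_j,v_j$ for $j\geq2$. Take
\[
P=\bigotimes_{j\geq2}\C[u_j]\otimes\big(\C[v_j^{\pm1}]/\C[v_j]\big),
\]
a finite-dimensional $F$, and $s\neq0$. The simple module $N=T(P,F,s)$ has finite-dimensional $\ft$-weight spaces. As $h_1\in\ft$, so does $L(N)$, by Lemma~\ref{lfin}. Taking the other $m-1$ factors trivial, we obtain a simple Harish-Chandra $\Vect(X)$-module of loop type. One of its lines has the simple highest weight $W$-module of highest weight $s$ as a subquotient. By the character formulae of Feigin and Fuchs \cite{FF}, the multiplicities of this $W$-module grow faster than any polynomial.
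\end{proof}

\begin{thebibliography}{MZ2}
\bibitem[BF]{BF} Y.~Billig, V.~Futorny, Classification of irreducible representations of Lie algebra of vector fields on a torus, J. Reine Angew. Math. 720 (2016), 199--216.
\bibitem[BFN]{BFN} Y.~Billig, V.~Futorny, J.~Nilsson, Representations of Lie algebras of vector fields on affine varieties, Israel J. Math. 233 (2019), 379--399.
\bibitem[BN]{BN} Y.~Billig, J.~Nilsson, Representations of the Lie algebra of vector fields on a sphere, J. Pure Appl. Algebra 223 (2019), 3581--3593.
\bibitem[BZ]{BZ} Y.~Billig, K.~Zhao, Weight modules over exp-polynomial Lie algebras, J. Pure Appl. Algebra 191 (2004), 23--42.
\bibitem[FF]{FF} B.~Feigin, D.~Fuchs, Representations of the Virasoro algebra, in: Representation of Lie groups and related topics, Gordon and Breach, 1990, 465--554.
\bibitem[Fe]{Fe} S.~Fernando, Lie algebra modules with finite-dimensional weight spaces, I, Trans. Amer. Math. Soc. 322 (1990), 757--781.
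\bibitem[Gr]{Gr} J.~Grabowski, Isomorphisms and ideals of the Lie algebras of vector fields, Invent. Math. 50 (1978), 13--33.
\bibitem[GS]{GS} D.~Grantcharov, V.~Serganova, Simple weight modules with finite weight multiplicities over the Lie algebra of polynomial vector fields, J. Reine Angew. Math. 792 (2022), 93--114; arXiv:2102.09064.
\bibitem[LLZ]{LLZ} G.~Liu, R.~Lu, K.~Zhao, Irreducible Witt modules from Weyl modules and $\mathfrak{gl}_n$-modules, J. Algebra 511 (2018), 164--181.
\bibitem[LZZ]{LZZ} G.~Liu, X.~Zheng, Y.~Zhao, Classification of simple cuspidal modules over nongraded Witt Lie algebras, arXiv:2607.28114.
\bibitem[Lu]{Lu} D.~Luna, Slices \'etales, M\'em. Soc. Math. France 33 (1973), 81--105.
\bibitem[MP]{MP} C.~Martin, A.~Piard, Indecomposable modules over the Virasoro Lie algebra and a conjecture of V.~Kac, Comm. Math. Phys. 137 (1991), 109--132.
\bibitem[M1]{M1} O.~Mathieu, Classification of Harish-Chandra modules over the Virasoro Lie algebra, Invent. Math. 107 (1992), 225--234.
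\bibitem[M2]{M2} O.~Mathieu, Classification of irreducible weight modules, Ann. Inst. Fourier 50 (2000), 537--592.
\bibitem[MZ1]{MZ1} V.~Mazorchuk, K.~Zhao, Classification of simple weight Virasoro modules with a finite-dimensional weight space, J. Algebra 307 (2007), 209--214; arXiv:math/0507195.
\bibitem[MZ2]{MZ2} V.~Mazorchuk, K.~Zhao, Supports of weight modules over Witt algebras, Proc. Roy. Soc. Edinburgh Sect. A 141 (2011), 155--170; arXiv:0906.0947.
\bibitem[MoP]{MoP} A.~Moy, G.~Prasad, Unrefined minimal $K$-types for $p$-adic groups, Invent. Math. 116 (1994), 393--408.
\bibitem[Se]{Se} A.~Seidenberg, Differential ideals in rings of finitely generated type, Amer. J. Math. 89 (1967), 22--42.
\bibitem[XL]{XL} Y.~Xue, R.~L\"u, Classification of simple bounded weight modules of the Lie algebra of vector fields on $\C^n$, Israel J. Math. 253 (2023), 445--468; arXiv:2001.04204.
\end{thebibliography}

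\end{document}
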